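\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Generic Absence of Eigenvalues]{Generic Absence of Eigenvalues for Ergodic Schr\"odinger Operators}
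\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For ergodic Schr\"odinger operators on $\Z$, a generic continuous sampling function is known to give singular spectrum, but eigenvalues have been excluded only under repetition hypotheses on the base dynamics. We remove these hypotheses. For every action of $\Z^d$ by homeomorphisms of a compact metric space and every invariant probability measure, a generic continuous sampling function almost surely gives no eigenvalues. Hence the generic spectral type on $\Z$ is purely singular continuous over every aperiodic ergodic system. Also, localization in the Anderson model can be destroyed, in every dimension and at every disorder, by an arbitrarily small stationary perturbation. For quasiperiodic operators, eigenvalues are generically absent in every little H\"older class, for all frequencies. The main tool is a fixed point argument that forces localization centers into resonance without any symmetry of the potential.
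\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the spectral type of a typical Schr\"odinger operator with a dynamically defined potential. Let $\Omega$ be a compact metric space, let $\{T^n\}_{n\in\Z^d}$ be an action of $\Z^d$ on $\Omega$ by homeomorphisms, and let $\mu$ be an invariant Borel probability measure. A sampling function $f\in C(\Omega)=C(\Omega,\R)$ and a point $\omega\in\Omega$ define the operator
\begin{equation}\label{H}
H_{f,\omega}=\Delta+V_{f,\omega},\qquad V_{f,\omega}(n)=f(T^n\omega),
\end{equation}
on $\ell^2(\Z^d)$, where $[\Delta\psi](n)=\sum_{|k-n|=1}\psi(k)$. A property is called generic if it holds on a residual set. Background on these operators can be found in \cite{Dam}.

For $d=1$, Avila and Damanik \cite{AD} proved that a generic $f$ gives no absolutely continuous spectrum, whatever the aperiodic ergodic base. The question we answer is whether the point spectrum is generically absent in the same generality.

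\subsection{From symmetric resonances to forced resonances}

The closest earlier result is due to Boshernitzan and Damanik \cite{BD}. It rests on the following notion.

\begin{definition}[Metric repetition property]
Let $d=1$. The system $(\Omega,T,\mu)$ has the metric repetition property if the following holds for a set of $\omega$ of positive measure. For every $\varepsilon>0$ and $r\geq1$, there is $q\geq 1$ such that
\begin{equation*}
\dist(T^n\omega,T^{n+q}\omega)<\varepsilon,\qquad 0\leq n\leq rq.
\end{equation*}
\end{definition}

For ergodic systems with this property, Gordon's lemma \cite{Go1} shows that a generic $f$ almost surely gives no eigenvalues \cite{BD}. The property holds for minimal translations of tori. It holds for the skew-shift exactly when the frequency is not badly approximable \cite{BD}, and it fails for nontrivial Bernoulli shifts. In higher dimensions, Han and Yang \cite{HY} used a Gordon-type argument for shifts of $\T^d$. They cover almost every frequency when $d=2$, and frequencies subject to an arithmetic condition when $d\geq3$.

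For strongly mixing dynamics the known results point the other way. Localization holds for independent potentials in one dimension \cite{CKM} and, for regular distributions, at large disorder in any dimension \cite{AM}. It also holds for classes of H\"older sampling functions over hyperbolic maps \cite{ADZ}. A single operator with dense point spectrum can be delocalized by a rank one perturbation \cite{DMS,Go2}; see also \cite{Sim}, and \cite{DEF} for hybridization of eigenfunctions under local perturbations. Those perturbations are not stationary, so they do not address the question above.

Reflection symmetry is a second classical obstruction to localization \cite{JS}. Our starting point is the recent description of this obstruction by Liu and Wang \cite{LW}. For an even quasiperiodic potential at a symmetric phase, each localization center is in exact resonance with its mirror image. The two corresponding eigenvalues cannot coincide, because the eigenvalue equation keeps them an explicit exponentially small distance apart. The eigenfunctions share their mass between the two centers, and a wavepacket tunnels from one to the other. In \cite{LW} this gives logarithmic transport for a dense set of phases.

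We use the same conflict between resonance and separation of eigenvalues. A general system has no symmetry to provide the resonance, so we create it by changing $f$. The conflict then shows that an eigenfunction cannot keep its mass at one center under all small changes of $f$. The next definition describes what will be ruled out.

A \emph{weight} is a function $\rho:\Z^d\to[1,\infty)$ with $\rho(n+k)\leq\rho(n)\rho(k)$. Let $\ell^2_\rho$ be the real Hilbert space with norm
\begin{equation*}
\|\psi\|_\rho^2=\sum_{n\in\Z^d}\rho(n)\psi(n)^2 .
\end{equation*}
It is invariant under translations. Norms and inner products without a subscript are those of $\ell^2(\Z^d)$. The main case is $\rho\equiv1$.

\begin{definition}[Stable center]\label{stable}
Let $\rho$ be a weight and let $\cB$ be a Banach space continuously embedded in $C(\Omega)$. For $\phi\in\ell^2_\rho$ with $\|\phi\|=1$, $0<\delta<1$, and $h\in C(\Omega)$, put
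\begin{equation*}
G_{\phi,\delta}(h)=\{\omega: H_{h,\omega}\text{ has an eigenfunction $\psi$ with }\|\psi-\phi\|_\rho\leq\delta\}.
\end{equation*}
A function $f\in\cB$ has a \emph{stable center} if there is such a $\phi$, with $\phi(0)>0$, for which the following holds. For every $0<\delta<1$, there is a Borel set $X\subseteq G_{\phi,\delta}(f)$ with $\mu(X)>0$ and
\begin{equation}\label{persist}
\mu\big(X\setminus G_{\phi,\delta}(h)\big)\to0\qquad\text{as $h\to f$ in $\cB$.}
\end{equation}
\end{definition}

\subsection{Generic continuous spectrum}

Our main theorem requires no hypothesis on the dynamics.

\begin{theorem}\label{main}
Let $d\geq1$ and let $(\Omega,T,\mu)$ be as above. The set of $f\in C(\Omega)$ such that $H_{f,\omega}$ has no eigenvalues for $\mu$-almost every $\omega$ is a dense $G_\delta$. For each such $f$, eigenvalues are also absent for a residual set of $\omega\in\supp\mu$.
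\end{theorem}

Together with \cite{AD}, this determines the generic spectral type in one dimension.

\begin{theorem}\label{sc}
Let $d=1$ and let $\mu$ be ergodic and non-atomic. For generic $f\in C(\Omega)$, the operator $H_{f,\omega}$ has purely singular continuous spectrum for $\mu$-almost every $\omega$.
\end{theorem}

Theorem~\ref{sc} applies, for example, to Bernoulli shifts, hyperbolic toral automorphisms, and the skew-shift with any irrational frequency. For Bernoulli shifts we obtain the following instability of Anderson localization.

\begin{corollary}\label{anderson}
Let $\{\omega_n\}_{n\in\Z^d}$ be independent and identically distributed, with a nonconstant law of compact support $S\subset\R$. Let $T$ be the shift. For every $\lambda\in\R$ and $\varepsilon>0$, there is $g\in C(S^{\Z^d})$ with $\|g\|_\infty<\varepsilon$ such that
\begin{equation*}
\Delta+\lambda\omega_n+g(T^n\omega)
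\end{equation*}
almost surely has no eigenvalues. If $d=1$, then $g$ can be chosen so that the spectrum is almost surely purely singular continuous.
\end{corollary}

The method also works for more regular sampling functions. We write $\Lip(\cdot)$ for the Lipschitz constant, and $C^{0,1}(\Omega)$ for the Banach space of real Lipschitz functions.

\begin{theorem}\label{criterion}
Assume that every $T^n$ is Lipschitz. Let $\cB$ be a Banach space continuously embedded in $C(\Omega)$, and assume that $C^{0,1}(\Omega)$ is densely and compactly embedded in $\cB$. Then for generic $f\in\cB$ and $\mu$-almost every $\omega$, no eigenfunction $\psi$ of $H_{f,\omega}$ satisfies
\begin{equation}\label{weighted}
\sum_{n\in\Z^d}\Lip(T^n)\,|\psi(n)|^2<\infty.
\end{equation}
\end{theorem}

To apply this, let $\varpi:(0,\infty)\to(0,\infty)$ be nondecreasing, with $\varpi(t)/t\to\infty$ as $t\to0$. Let $c^\varpi(\Omega)$ be the closure of the Lipschitz functions in the norm
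\begin{equation*}
\|f\|_\infty+\sup_{\omega\neq\omega'}\frac{|f(\omega)-f(\omega')|}{\varpi(\dist(\omega,\omega'))}.
\end{equation*}
The choice $\varpi(t)=t^\kappa$, $0<\kappa<1$, gives the little H\"older space. The log-Lipschitz modulus is also allowed.

\begin{theorem}\label{qp}
Let $\varpi$ be as above.
\begin{enumerate}
\item Let $b,d\geq1$, let $\alpha_1,\dots,\alpha_d\in\T^b$ be arbitrary, and let $T^n\theta=\theta+\sum_in_i\alpha_i$. For generic $f\in c^\varpi(\T^b)$, the operator $H_{f,\theta}$ has no eigenvalues for Lebesgue almost every $\theta$.
\item Let $d=1$, $\alpha\in\T$, and $T(x,y)=(x+\alpha,y+x)$. For generic $f\in c^\varpi(\T^2)$ and Lebesgue almost every $(x,y)$, no eigenfunction satisfies $\sum_n|n||\psi(n)|^2<\infty$. In particular, Anderson localization fails.
\end{enumerate}
\end{theorem}

Part (1) is false in the class $C^2$; see Remark~\ref{C2}. We make no claim about absolutely continuous spectrum when $d\geq2$, or in the setting of Theorems~\ref{criterion} and~\ref{qp}.

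\subsection{Idea of the proof}

The largest value that a normalized eigenfunction can take at the origin is upper semicontinuous in $f$. Its average over $\omega$ is therefore continuous at a generic $f$. Proposition~\ref{dichotomy} deduces that a generic $f$ either has no eigenfunctions or has a stable center. Arguing at continuity points of a semicontinuous quantity is a familiar device, used for Lyapunov exponents by Bochi \cite{Bo}.

Suppose that $f$ has a stable center. Then a positive density of lattice sites carry eigenfunctions of nearly the same shape, and most of them survive any given small perturbation. Raising the potential at one such site raises the corresponding eigenvalue. We fix a finite grid of energies and try to move each of these eigenvalues to a nearby grid point.

The adjustments interfere with each other by much more than the accuracy we need, so they must be made all at once. We do this with Brouwer's theorem in Propositions~\ref{tuneC} and~\ref{tuneL}. For every $\eta>0$, some perturbation puts a fixed density of eigenvalues within distance $\eta$ of the grid, and the grid does not depend on $\eta$.

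This is incompatible with the separation of eigenvalues. By Lemma~\ref{gap}, an interval of length $e^{-CL}$ holds at most a fraction $2/L$ of all eigenvalues. Hence stable centers do not exist.

\section{Stability of eigenfunctions}

Fix a weight $\rho$ and a Banach space $\cB$ continuously embedded in $C(\Omega)$. Let $\nu_{h,\omega}$ be the spectral measure of $H_{h,\omega}$ and $\delta_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{atom}
H_{h,\omega}\psi=E\psi\quad\Longrightarrow\quad \psi(0)^2\leq\nu_{h,\omega}(\{E\})\,\|\psi\|^2 .
\end{equation}
Since the operators are real, it is enough to consider real eigenfunctions.

\subsection{Semicontinuity}

We will use the following compactness property several times. Suppose that $h_j\to h$ uniformly, $\omega_j\to\omega$, and $E_j\to E$. Suppose also that $H_{h_j,\omega_j}\psi_j=E_j\psi_j$, with $\psi_j$ bounded in $\ell^2_\rho$. Then a subsequence of $\psi_j$ converges weakly in $\ell^2_\rho$, hence pointwise, and the limit solves $H_{h,\omega}\psi=E\psi$. In particular, the sets $G_{\phi,\delta}(h)$ are compact.

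Let $\mathcal J$ be the countable family of compact intervals with rational endpoints. For $J\in\mathcal J$, define
\begin{equation}\label{aJ}
a_J(h,\omega)=\max\{\psi(0):\ \|\psi\|_\rho\leq1,\ H_{h,\omega}\psi=E\psi\text{ for some }E\in J\},
\end{equation}
where $\psi=0$ is allowed. By the compactness property, the maximum is attained and $a_J:C(\Omega)\times\Omega\to[0,1]$ is upper semicontinuous. By Fatou's lemma,
\begin{equation*}
A_J(h)=\int_\Omega a_J(h,\omega)\,\mathrm d\mu(\omega)
\end{equation*}
is upper semicontinuous on $\cB$.

Let $\cZ$ be the set of $f\in\cB$ such that, for $\mu$-almost every $\omega$, the operator $H_{f,\omega}$ has no eigenfunction in $\ell^2_\rho$.

\begin{lemma}\label{Gdelta}
We have $\cZ=\bigcap_{J\in\mathcal J}\{A_J=0\}$, and $\cZ$ is a $G_\delta$ subset of $\cB$. For each $f$, the set of $\omega$ for which $H_{f,\omega}$ has no eigenfunction in $\ell^2_\rho$ is a $G_\delta$ subset of $\Omega$.
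\end{lemma}

\begin{proof}
If $\psi\in\ell^2_\rho$ is an eigenfunction of $H_{f,\omega}$, then $\psi(\cdot+n)\in\ell^2_\rho$ is an eigenfunction of $H_{f,T^n\omega}$. Thus $H_{f,\omega}$ has no eigenfunction in $\ell^2_\rho$ if and only if $a_J(f,T^n\omega)=0$ for all $J$ and $n$. The formula for $\cZ$ follows from the invariance of $\mu$. The other claims hold because the zero set of a nonnegative upper semicontinuous function is a $G_\delta$.
\end{proof}

\begin{proposition}\label{dichotomy}
A generic $f\in\cB$ either belongs to $\cZ$ or has a stable center.
\end{proposition}

\begin{proof}
The continuity points of a bounded upper semicontinuous function on a complete metric space form a residual set. We may therefore assume that every $A_J$ is continuous at $f$. Suppose that $f\notin\cZ$.

We first choose $\phi$. Let $U_J$ be the set of $\omega$ for which $a_J(f,\omega)>0$ and the maximum in \eqref{aJ} is attained at a unique vector. We claim that
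\begin{equation}\label{unique}
\bigcup_{J}\{\omega:a_J(f,\omega)>0\}\subseteq\bigcup_JU_J .
\end{equation}
For $\omega$ on the left side, there is $E$ such that the functional $\psi\mapsto\psi(0)$ is nonzero on the closed subspace $\ker(H_{f,\omega}-E)\cap\ell^2_\rho$ of $\ell^2_\rho$. On the unit ball of this subspace it has a unique maximizer, with value $a>0$. Choose $J\in\mathcal J$ containing $E$ with $\nu_{f,\omega}(J\setminus\{E\})<a^2$. By \eqref{atom}, the other energies in $J$ give values smaller than $a$ in \eqref{aJ}. Hence $\omega\in U_J$, which proves \eqref{unique}.

Since $f\notin\cZ$, some $U_J$ has positive outer measure. Fix this $J$, and let $\psi_\omega$ be the maximizer for $\omega\in U_J$. There is $\xi\in\{\psi_\omega:\omega\in U_J\}$ such that
\begin{equation}\label{near}
\{\omega\in U_J:\|\psi_\omega-\xi\|_\rho<\sigma\}
\end{equation}
has positive outer measure for every $\sigma>0$. Otherwise, by the separability of $\ell^2_\rho$, the set $U_J$ would be a countable union of null sets. We have $\|\xi\|_\rho=1$ and $\xi(0)>0$. Set $\phi=\xi/\|\xi\|$.

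Now let $0<\delta<1$ and $\sigma=\delta\|\xi\|$. Define $\widetilde a(h,\omega)$ as in \eqref{aJ}, with the additional constraint
\begin{equation*}
\langle\psi,\xi\rangle_\rho\leq1-\sigma^2/2 .
\end{equation*}
This constraint is weakly closed and is satisfied by $\psi=0$. So the maximum is attained, and $\widetilde a$ is nonnegative and upper semicontinuous. If $\widetilde a(h,\omega)<a_J(h,\omega)$, then a maximizer $\psi$ in \eqref{aJ} has $\|\psi\|_\rho=1$ and violates the constraint, so that $\|\psi-\xi\|_\rho<\sigma$. Dividing by $\|\xi\|$, we get
\begin{equation}\label{inG}
\widetilde a(h,\omega)<a_J(h,\omega)\quad\Longrightarrow\quad\omega\in G_{\phi,\delta}(h).
\end{equation}
Let $X=\{\omega:\widetilde a(f,\omega)<a_J(f,\omega)\}$. This Borel set contains \eqref{near}, so $\mu(X)>0$. By \eqref{inG}, $X\subseteq G_{\phi,\delta}(f)$.

It remains to check \eqref{persist}. Let $h_j\to f$ in $\cB$. By upper semicontinuity, the positive part of $a_J(h_j,\cdot)-a_J(f,\cdot)$ tends to zero pointwise, and hence in $L^1(\mu)$. Since $A_J(h_j)\to A_J(f)$, the negative part also tends to zero in $L^1(\mu)$. Along a subsequence, for almost every $\omega\in X$,
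\begin{equation*}
\lim_j a_J(h_j,\omega)=a_J(f,\omega)>\widetilde a(f,\omega)\geq\limsup_j\widetilde a(h_j,\omega).
\end{equation*}
By \eqref{inG}, $\mu(X\setminus G_{\phi,\delta}(h_j))\to0$ along this subsequence. As the sequence $h_j$ was arbitrary, \eqref{persist} follows.
\end{proof}

\subsection{Isolating the centers}\label{isolate}

Until the end of Section~\ref{resonance}, we assume that $f$ has a stable center, with profile $\phi$. Put
\begin{equation*}
m=\phi(0)^2,\qquad M_0=\|f\|_\infty+1,\qquad C_0=\|\phi\|_\rho^2+1,
\end{equation*}
and let $Q_r=[-r,r]^d\cap\Z^d$. Choose $R$ with
\begin{equation}\label{R}
\sum_{n\notin Q_R}\rho(n)\phi(n)^2\leq\frac m8 .
\end{equation}
By continuity, we can fix $0<\delta<1$ with the following property. Whenever $\|\psi-\phi\|_\rho\leq\delta$ and $\|\psi'-\phi\|_\rho\leq\delta$, we have $\langle\psi,\psi'\rangle>0$ and
\begin{gather}
\sum_n\rho(n)\bigg|\frac{\psi(n)\psi'(n)}{\langle\psi,\psi'\rangle}-\phi(n)^2\bigg|\leq\frac m8,\label{delta1}\\
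\langle\phi,\psi\rangle^2\geq\frac34\|\psi\|^2,\qquad \psi(0)^2\geq\frac m2\|\psi\|^2.\label{delta2}
\end{gather}
We abbreviate $G(h)=G_{\phi,\delta}(h)$, and take $X$ from Definition~\ref{stable}.

Two eigenfunctions within distance $\delta$ of $\phi$ are not orthogonal, so they have the same eigenvalue. For $\omega\in G(h)$ we call this eigenvalue $E_h(\omega)$. By the compactness property, $E_h$ is continuous on $G(h)$.

The next lemma compares two such eigenvalues. For $d=1$, it is the Wronskian identity summed over the whole line.

\begin{lemma}\label{variation}
Let $\omega\in G(h)$ and $\omega'\in G(h')$. There is a real sequence $w$ such that
\begin{equation*}
E_{h'}(\omega')-E_h(\omega)=\sum_nw(n)\big(h'(T^n\omega')-h(T^n\omega)\big)
\end{equation*}
and
\begin{equation*}
\sum_n\rho(n)\big|w(n)-\phi(n)^2\mathbf 1_{Q_R}(n)\big|\leq\frac m4,\qquad \sum_n\rho(n)|w(n)|\leq C_0 .
\end{equation*}
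\end{lemma}

\begin{proof}
Let $\psi$ and $\psi'$ be the corresponding eigenfunctions. By self-adjointness,
\begin{equation*}
\big(E_{h'}(\omega')-E_h(\omega)\big)\langle\psi,\psi'\rangle=\langle\psi,(V_{h',\omega'}-V_{h,\omega})\psi'\rangle .
\end{equation*}
Take $w(n)=\psi(n)\psi'(n)/\langle\psi,\psi'\rangle$, and use \eqref{R} and \eqref{delta1}.
\end{proof}

We now shrink $X$ so that sites which are adjusted independently lie far apart.

\begin{lemma}\label{K}
There are disjoint compact sets $K\subseteq X$ and $K'\subseteq\Omega$ with $\mu(K)>0$, and a number $m_*\in[m,1]$, such that
\begin{equation}\label{control}
\sum_{n\in Q_R}\phi(n)^2s(T^n\omega)=m_*s(\omega)
\end{equation}
for every $\omega\in K$ and every function $s:\Omega\to\R$ that vanishes on $K'$.
\end{lemma}

\begin{proof}
The set $\{n\in Q_R:T^n\omega=\omega\}$ takes finitely many values. Hence it equals a fixed set $\Gamma\ni0$ for all $\omega$ in some compact $X_1\subseteq X$ of positive measure. Let $\omega_0$ be a point in the support of the restriction of $\mu$ to $X_1$. Let $K$ be the intersection of $X_1$ with a closed ball around $\omega_0$, so small that $T^nK\cap K=\emptyset$ for all $n\in Q_R\setminus\Gamma$. Then take
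\begin{equation*}
K'=\bigcup_{n\in Q_R\setminus\Gamma}T^nK,\qquad m_*=\sum_{n\in\Gamma}\phi(n)^2.\qedhere
\end{equation*}
\end{proof}

\section{Separation of many eigenvalues}

In \cite[Lemma 3.2]{LW}, two eigenvalues are separated by means of the elementary exponential bound on solutions of the eigenvalue equation. We need a version for many eigenvalues and for every $d$. It amounts to the log-H\"older continuity of the density of states, due to Craig and Simon \cite{CS}. We include a proof by dimension counting, in the manner of \cite{DS,BK}, because the uniformity in the potential is essential. Set
\begin{equation*}
B=8d+4M_0 .
\end{equation*}

\begin{lemma}\label{gap}
Let $\|V\|_\infty\leq M_0$, and let $L\geq3$ and $k\geq1$ be integers. Let $H_\Lambda$ be the restriction of $\Delta+V$ to $\Lambda=\{1,\dots,kL\}^d$. For every $E\in\R$, the interval $(E-B^{-L},E+B^{-L})$ contains at most $2\#\Lambda/L$ eigenvalues of $H_\Lambda$, counted with multiplicity.
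\end{lemma}

\begin{proof}
We may assume that $|E|\leq2d+M_0+1$, since otherwise the interval misses the spectrum. Exactly $2\#\Lambda/L$ sites of $\Lambda$ have $n_1\equiv0$ or $1$ modulo $L$. If the claim fails, some nonzero combination $\psi$ of the eigenfunctions in question vanishes at all of these sites. With $r=(H_\Lambda-E)\psi$, we then have
\begin{equation}\label{quasi}
\|r\|<B^{-L}\|\psi\| .
\end{equation}

Let $\psi_j$ and $r_j$ be the restrictions to the layer $n_1=j$, and put $\psi_0=0$. For $1\leq j<kL$,
\begin{equation*}
\psi_{j+1}=r_j-\psi_{j-1}-(S_j-E)\psi_j ,
\end{equation*}
where $S_j$ is the restriction of $H_\Lambda$ to that layer. Here $\|S_j-E\|\leq B/2-1$. Thus $p_j=\max\{\|\psi_j\|,\|\psi_{j-1}\|\}$ satisfies
\begin{equation*}
p_{j+1}\leq\frac B2p_j+\|r_j\|,\qquad p_{iL+1}=0\quad(0\leq i<k).
\end{equation*}
It follows that, for $iL<j\leq(i+1)L$,
\begin{equation*}
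\|\psi_j\|\leq (B/2)^{L}\max_{iL<l\leq(i+1)L}\|r_l\| .
\end{equation*}
Squaring and summing gives $\|\psi\|\leq\sqrt L\,(B/2)^L\|r\|\leq B^L\|r\|$. This contradicts \eqref{quasi}.
\end{proof}

\begin{corollary}\label{few}
Let $\cE\subset\R$ be finite, and let $h\in C(\Omega)$ satisfy $\|h\|_\infty\leq M_0$. For every integer $L\geq3$,
\begin{equation*}
\mu\{\omega\in G(h):\dist(E_h(\omega),\cE)<B^{-L}\}\leq\frac{4\,\#\cE}{mL}.
\end{equation*}
\end{corollary}

\begin{proof}
Let $N_h=\int\nu_{h,\omega}\,\mathrm d\mu(\omega)$. Average over $\omega$ the normalized eigenvalue counting measure of $H_{h,\omega}$ restricted to $\Lambda$. By the invariance of $\mu$, each moment of this average converges to the corresponding moment of $N_h$ as $k\to\infty$. The supports are uniformly bounded, so the measures converge weakly. Since the intervals in Lemma~\ref{gap} are open,
\begin{equation*}
N_h\{E:\dist(E,\cE)<B^{-L}\}\leq\frac{2\,\#\cE}{L}.
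\end{equation*}
On the other hand, \eqref{atom} and \eqref{delta2} give $\nu_{h,\omega}(\{E_h(\omega)\})\geq m/2$ for every $\omega\in G(h)$.
\end{proof}

\section{Construction of resonances}\label{resonance}

The eigenvalue $E_h(\omega)$ is defined only on $G(h)$, and this set varies with $h$. A fixed point argument needs a substitute that is defined everywhere. Let $\chi(t)=\max\{-1,\min\{1,t\}\}$. For $\eta>0$, $e\in\R$, and $V\in[-M_0,M_0]^{\Z^d}$, put
\begin{equation*}
\Phi_\eta(V,e)=\Big\langle\phi,\chi\Big(\frac{\Delta+V-e}{\eta}\Big)\phi\Big\rangle\in[-1,1].
\end{equation*}

\begin{lemma}\label{sign}
The function $\Phi_\eta$ is continuous in $(V,e)$, with the product topology in $V$. If $\|h\|_\infty\leq M_0$ and $\omega\in G(h)$, then for either sign,
\begin{equation}\label{signeq}
\pm(E_h(\omega)-e)\geq\eta\quad\Longrightarrow\quad\pm\Phi_\eta(V_{h,\omega},e)\geq\frac12 .
\end{equation}
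\end{lemma}

\begin{proof}
Pointwise convergence of uniformly bounded potentials implies strong convergence of the operators, and hence of continuous functions of them. This proves continuity. By \eqref{delta2}, the spectral measure of $\phi$ has mass at least $3/4$ at $E_h(\omega)$. Under the hypothesis of \eqref{signeq}, this gives $\pm\Phi_\eta\geq3/4-1/4$.
\end{proof}

\subsection{Continuous sampling functions}

We use the hyperfiniteness of measure-preserving actions of $\Z^d$ \cite{OW,CFW}. It states that there is an increasing sequence of Borel equivalence relations on $\Omega$, each with finite classes, whose union agrees with the orbit relation of $T$ on an invariant set of full measure. The action need not be free.

\begin{proposition}\label{tuneC}
Let $\cB=C(\Omega)$ and $\rho\equiv1$. There is a finite set $\cE\subset\R$ with the following property. For every $\eta>0$, some $h\in C(\Omega)$ with $\|h\|_\infty\leq M_0$ satisfies
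\begin{equation}\label{many}
\mu\{\omega\in G(h):\dist(E_h(\omega),\cE)<\eta\}\geq\frac{\mu(K)}{10}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{persist}, there is $0<\varepsilon\leq1$ such that
\begin{equation}\label{loss1}
\mu(K\setminus G(f+g))\leq\frac{\mu(K)}4\qquad\text{for all $g\in C(\Omega)$ with $\|g\|_\infty\leq\varepsilon$.}
\end{equation}
For $\omega\in K$, let $e(\omega)$ be the largest multiple of $m\varepsilon/2$ not exceeding $E_f(\omega)$. Then $e$ is Borel, $\cE=e(K)$ is finite, and
\begin{equation}\label{grid}
|e(\omega)-E_f(\omega)|\leq\frac{m\varepsilon}2 .
\end{equation}

Fix $\eta>0$. By Lemma~\ref{sign} and the compactness of $[-M_0,M_0]^{\Z^d}$, there is $r\geq R$ such that
\begin{equation}\label{local}
|\Phi_\eta(V,e)-\Phi_\eta(V',e)|\leq\frac14\qquad\text{if $e\in\cE$ and $V=V'$ on $Q_r$.}
\end{equation}
By hyperfiniteness, there is a Borel equivalence relation with finite classes $[\omega]$ such that
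\begin{equation}\label{loss2}
\mu\{\omega:T^n\omega\notin[\omega]\text{ for some }n\in Q_r\}\leq\frac{\mu(K)}4 .
\end{equation}

We first work in a single class $C$. Regard each $s\in[-\varepsilon,\varepsilon]^{C\cap K}$ as a function on $\Omega$ that vanishes outside $C\cap K$. Define a continuous map $F$ of this cube into itself by
\begin{equation*}
[Fs](\omega)=\varepsilon\,\chi\bigg(\frac{s(\omega)-\Phi_\eta(V_{f+s,\omega},e(\omega))}{\varepsilon}\bigg),\qquad\omega\in C\cap K .
\end{equation*}
By Brouwer's theorem, $F$ has a fixed point $s$. At this fixed point, $s(\omega)=-\varepsilon$ wherever $\Phi_\eta$ is positive, and $s(\omega)=\varepsilon$ wherever $\Phi_\eta$ is negative. Replace the coordinates lying in $(-\varepsilon,\varepsilon)$ by sufficiently close rational multiples of $\varepsilon$. By continuity, the resulting vector $s_C$ satisfies, for all $\omega\in C\cap K$,
\begin{equation}\label{equil}
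\pm\Phi_\eta(V_{f+s_C,\omega},e(\omega))\geq\frac14\quad\Longrightarrow\quad s_C(\omega)=\mp\varepsilon .
\end{equation}

These vectors can be chosen measurably. List each $C\cap K$ according to a Borel linear order on $\Omega$. Then take the first vector satisfying \eqref{equil} in a fixed enumeration of the countably many candidates. Setting $s(\omega)=s_{[\omega]}(\omega)$, we obtain a Borel function $s:\Omega\to[-\varepsilon,\varepsilon]$ that vanishes outside $K$. By the theorems of Lusin and Tietze, there is $g\in C(\Omega)$ with
\begin{equation}\label{loss3}
\|g\|_\infty\leq\varepsilon,\qquad\mu\{g\neq s\}\leq\frac{\mu(K)}{4\,\#Q_r}.
\end{equation}
Put $h=f+g$.

Let $Y$ be the set of $\omega\in K\cap G(h)$ such that $T^n\omega\in[\omega]$ and $g(T^n\omega)=s(T^n\omega)$ for all $n\in Q_r$. By \eqref{loss1}, \eqref{loss2}, and \eqref{loss3}, we have $\mu(Y)\geq\mu(K)/4$. It suffices to show that $|E_h-e|<\eta$ on $Y$.

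Let $\omega\in Y$ and $C=[\omega]$. Lemma~\ref{variation} and \eqref{control} give
\begin{equation}\label{shift}
|E_h(\omega)-E_f(\omega)-m_*s(\omega)|\leq\frac{m\varepsilon}4 .
\end{equation}
Suppose that $E_h(\omega)\geq e(\omega)+\eta$. The potentials $V_{h,\omega}$ and $V_{f+s_C,\omega}$ agree on $Q_r$. So \eqref{signeq} and \eqref{local} give $\Phi_\eta(V_{f+s_C,\omega},e(\omega))\geq1/4$, and \eqref{equil} gives $s(\omega)=-\varepsilon$. By \eqref{shift} and \eqref{grid},
\begin{equation*}
E_h(\omega)\leq E_f(\omega)-\frac{3m\varepsilon}4<e(\omega),
\end{equation*}
a contradiction. If $E_h(\omega)\leq e(\omega)-\eta$, the same steps give $s(\omega)=\varepsilon$ and $E_h(\omega)>e(\omega)$, again a contradiction.
\end{proof}

\subsection{Regular sampling functions}

Lusin's theorem gives no control of the modulus of continuity. For Theorem~\ref{criterion}, we instead solve the fixed point problem inside a set of Lipschitz functions. We use the following standard variational inequality; see \cite{Br}.

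\begin{lemma}\label{VI}
Let $\cC\subset C(\Omega)$ be nonempty, compact and convex, and let $F:\cC\to L^1(\mu)$ be continuous. There is $g\in\cC$ such that
\begin{equation*}
\int F(g)\,(g'-g)\,\mathrm d\mu\geq0\qquad\text{for all }g'\in\cC .
\end{equation*}
\end{lemma}

\begin{proof}
If not, finitely many of the open sets $\{g:\int F(g)(g_i-g)\,\mathrm d\mu<0\}$, with $g_i\in\cC$, cover $\cC$. Let $\{\beta_i\}$ be a subordinate partition of unity. By Brouwer's theorem, the map $g\mapsto\sum_i\beta_i(g)g_i$ has a fixed point $g$ in the convex hull of the $g_i$. At this point,
\begin{equation*}
0=\sum_i\beta_i(g)\int F(g)(g_i-g)\,\mathrm d\mu<0,
\end{equation*}
which is impossible.
\end{proof}

\begin{proposition}\label{tuneL}
Assume the hypotheses of Theorem~\ref{criterion}, and let $\rho(n)=\max\{1,\Lip(T^n)\}$. Then the conclusion of Proposition~\ref{tuneC} holds.
\end{proposition}

\begin{proof}
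By \eqref{persist}, there is an open neighborhood $\mathcal N$ of $f$ in $\cB$ such that
\begin{equation}\label{N}
\|h\|_\infty\leq M_0,\qquad\mu(K\setminus G(h))\leq\frac{\mu(K)}{24}\qquad\text{for all }h\in\mathcal N .
\end{equation}
Choose a Lipschitz function $f_1\in\mathcal N$, and put
\begin{equation*}
K_1=K\cap G(f_1),\qquad D=C_0\Lip(f_1),\qquad M=1+\frac{4D}m .
\end{equation*}
For every Lipschitz function $v$,
\begin{equation}\label{orbit}
|v(T^n\omega')-v(T^n\omega)|\leq\rho(n)\Lip(v)\dist(\omega,\omega').
\end{equation}
Hence Lemma~\ref{variation} shows that $E_{f_1}$ is $D$-Lipschitz on $K_1$.

For $\varepsilon>0$, let
\begin{equation*}
\cC=\{g:\ \|g\|_\infty\leq\varepsilon,\ \Lip(g)\leq M,\ g=0\text{ on }K'\}.
\end{equation*}
This set contains $0$, and it is convex and compact in $C(\Omega)$. By the compact embedding, a sequence that is bounded in $C^{0,1}(\Omega)$ and tends to zero uniformly also tends to zero in $\cB$. We can therefore fix $\varepsilon$ so small that
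\begin{equation}\label{eps}
f_1+\cC\subseteq\mathcal N,\qquad\varepsilon\leq M\dist(K,K').
\end{equation}
The second condition is void if $K'$ is empty.

Next we choose the target energies. For each $\omega\in K_1$, at least one of the two numbers
\begin{equation*}
E_{f_1}(\omega)\pm\dist(E_{f_1}(\omega),m\varepsilon\Z)
\end{equation*}
lies in $m\varepsilon\Z$. Fix a sign for which this happens on a compact set $K_0\subseteq K_1$ with $\mu(K_0)\geq\mu(K_1)/2$. Call the corresponding function $e:K_1\to\R$. Then $\cE=e(K_0)$ is finite, and
\begin{equation}\label{target}
|e-E_{f_1}|\leq\frac{m\varepsilon}2,\qquad\Lip(e)\leq2D,\qquad\mu(K_0)\geq\frac{23}{48}\mu(K).
\end{equation}

Fix $\eta>0$, and define
\begin{equation*}
[F(g)](\omega)=\Phi_\eta(V_{f_1+g,\omega},e(\omega))\quad\text{for }\omega\in K_0,
\end{equation*}
with $F(g)=0$ outside $K_0$. By dominated convergence, $F:\cC\to L^1(\mu)$ is continuous. Let $g\in\cC$ be given by Lemma~\ref{VI}, and put $h=f_1+g$. On $K_1\cap G(h)$, define
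\begin{equation}\label{u}
u=g-\frac{E_h-e}{m_*}.
\end{equation}

We claim that $u$ extends to an element of $\cC$. By Lemma~\ref{variation} and \eqref{control}, we have $|E_h-E_{f_1}-m_*g|\leq m\varepsilon/4$ on $K_1\cap G(h)$. Together with \eqref{target}, this gives $|u|\leq\varepsilon$.

For $\omega,\omega'\in K_1\cap G(h)$, apply Lemma~\ref{variation} with $h'=h$, and treat the contributions of $f_1$ and $g$ separately. By \eqref{orbit} and \eqref{control},
\begin{equation*}
\big|E_h(\omega')-E_h(\omega)-m_*(g(\omega')-g(\omega))\big|\leq\Big(D+\frac{mM}4\Big)\dist(\omega,\omega').
\end{equation*}
Therefore
\begin{equation*}
\Lip(u)\leq\frac1m\Big(3D+\frac{mM}4\Big)\leq M .
\end{equation*}
Set $u=0$ on $K'$. By \eqref{eps}, the function remains $M$-Lipschitz. Extend it to $\Omega$ with the same Lipschitz constant by McShane's formula, and truncate it at $\pm\varepsilon$. This proves the claim.

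We test the variational inequality with
\begin{equation*}
g'=g+\eta\,\chi\Big(\frac{u-g}\eta\Big)=\max\big\{g-\eta,\min\{g+\eta,u\}\big\}.
\end{equation*}
This function is $M$-Lipschitz and lies between $g$ and $u$ at every point. So $g'\in\cC$. Let
\begin{equation*}
P=\{\omega\in K_0\cap G(h):|E_h(\omega)-e(\omega)|\geq\eta\}.
\end{equation*}
Since $m_*\leq1$, \eqref{u} gives $g'-g=-\eta\operatorname{sgn}(E_h-e)$ on $P$. By \eqref{signeq}, we have $F(g)(g'-g)\leq-\eta/2$ on $P$. On $K_0\setminus P$, this product is at most $\eta$. Hence
\begin{equation*}
0\leq\int F(g)(g'-g)\,\mathrm d\mu\leq-\frac\eta2\mu(P)+\eta\,\mu(K_0\setminus P),
\end{equation*}
so that $\mu(K_0\setminus P)\geq\mu(K_0)/3$. By \eqref{N} and \eqref{target},
\begin{equation*}
\mu\big((K_0\setminus P)\cap G(h)\big)\geq\Big(\frac{23}{144}-\frac1{24}\Big)\mu(K)\geq\frac{\mu(K)}{10}.
\end{equation*}
On this set $|E_h-e|<\eta$ and $e\in\cE$, which proves \eqref{many}.
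\end{proof}

\section{Proof of the main theorems}

\subsection{Absence of eigenvalues}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{criterion}]
For Theorem~\ref{main}, take $\cB=C(\Omega)$ and $\rho\equiv1$. For Theorem~\ref{criterion}, take $\rho(n)=\max\{1,\Lip(T^n)\}$. This is a weight, and a real $\psi\in\ell^2(\Z^d)$ belongs to $\ell^2_\rho$ exactly when \eqref{weighted} holds.

Suppose that some $f\in\cB$ has a stable center. Take $m$ and $K$ from Section~\ref{isolate}, and take $\cE$ from Proposition~\ref{tuneC} or Proposition~\ref{tuneL}. Apply that proposition with $\eta=B^{-L}$ and compare with Corollary~\ref{few}. We get
\begin{equation*}
0<\frac{\mu(K)}{10}\leq\frac{4\,\#\cE}{mL}\qquad\text{for every }L\geq3 .
\end{equation*}
This is impossible, because $K$, $\cE$, and $m$ do not depend on $L$.

Thus no $f\in\cB$ has a stable center. By Proposition~\ref{dichotomy} and Lemma~\ref{Gdelta}, $\cZ$ is a dense $G_\delta$. For $f\in\cZ$, the set of $\omega$ without eigenfunctions in $\ell^2_\rho$ is a $G_\delta$ of full measure. Its intersection with $\supp\mu$ is therefore residual in $\supp\mu$.
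\end{proof}

\subsection{Singular continuous spectrum}

The following is the main result of \cite{AD}.

\begin{theorem}\label{ADthm}
Let $T$ be a homeomorphism of a compact metric space $\Omega$, and let $\mu$ be a non-atomic ergodic Borel probability measure. For generic $f\in C(\Omega)$, the operator $H_{f,\omega}$ on $\ell^2(\Z)$ has no absolutely continuous spectrum for $\mu$-almost every $\omega$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{sc}]
Intersect the residual sets given by Theorems~\ref{main} and~\ref{ADthm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{anderson}]
Let $\Omega=S^{\Z^d}$ carry the product measure, which is ergodic and non-atomic. The function $f_0(\omega)=\lambda\omega_0$ is continuous. Choose $f$ with $\|f-f_0\|_\infty<\varepsilon$ in the dense set given by Theorem~\ref{main}, or by Theorem~\ref{sc} if $d=1$. Then take $g=f-f_0$.
\end{proof}

\subsection{Application to shifts and skew-shifts}

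\begin{proof}[Proof of Theorem~\ref{qp}]
The Lipschitz functions are dense in $c^\varpi$ by definition. If $\Lip(g)\leq M$ and $\|g\|_\infty\leq\varepsilon$, then
\begin{equation*}
\|g\|_{c^\varpi}\leq\varepsilon+\sup_{t>0}\frac{\min\{Mt,2\varepsilon\}}{\varpi(t)}.
\end{equation*}
For fixed $M$, the right side tends to zero with $\varepsilon$. By the Arzel\`a--Ascoli theorem, the embedding of $C^{0,1}$ in $c^\varpi$ is compact. Hence Theorem~\ref{criterion} applies, with $\mu$ equal to Lebesgue measure.

In case (1), we have $\Lip(T^n)=1$, so every eigenfunction satisfies \eqref{weighted}. In case (2),
\begin{equation*}
T^n(x,y)=\Big(x+n\alpha,\ y+nx+\frac{n(n-1)}2\alpha\Big),
\end{equation*}
so $\Lip(T^n)\leq1+|n|$. Thus every eigenfunction with $\sum_n|n||\psi(n)|^2<\infty$ satisfies \eqref{weighted}.
\end{proof}

\begin{remark}\label{C2}
Let $b=d=1$ and let the frequency be Diophantine. Suppose that $v\in C^2(\T)$ has exactly two critical points, both nondegenerate. Forman and VandenBoom \cite{FV} proved that $\lambda v$ gives almost sure Anderson localization for all large $\lambda$. Such functions $v$ form a nonempty open subset of $C^2(\T)$. If the set $\cZ$ of sampling functions without eigenvalues were residual in $C^2(\T)$, then $\bigcap_{k\geq1}k^{-1}\cZ$ would contain one of them, contradicting \cite{FV}. So Theorem~\ref{qp}(1) does not extend to $C^2$. Our argument does not decide the classes $C^{0,1}$ and $C^1$.
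\end{remark}

\end{document}
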